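# Motivic Brown–Gitler spectra and the Hopkins–Mahowald theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct the mod $p$ and integral motivic Brown–Gitler spectra over $\mathbb Z[1/p]$, using configuration spaces of the affine line. We deduce a motivic Hopkins–Mahowald theorem: in particular, $H\mathbb F_2$ is a motivic Thom spectrum over $\mathbb Z[1/2]$. We also prove the Mahowald–Kane splittings of $BPGL\langle1\rangle\wedge BPGL\langle1\rangle$ and $kq\wedge kq$ over every field whose characteristic differs from the prime.

## 1. Introduction

Fix a prime $p$ and put $S=\operatorname{Spec}\mathbb Z[1/p]$. Write $\mathbb 1$ for the motivic sphere, $H=H\mathbb F_p$ for Spitzweck's motivic cohomology spectrum, and $\mathbb M=\pi_{**}H$.

The $H$-module $H\wedge H$ is free on the monomials $\bar\tau^E\bar\xi^R$ in the conjugate Milnor generators, each $\bar\tau_i$ occurring at most once. We have
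$$|\bar\tau_i|=(2p^i-1,\,p^i-1),\qquad |\bar\xi_i|=(2p^i-2,\,p^i-1),\qquad \bar\xi_0=1.$$
The coproduct of $\mathcal A=\pi_{**}(H\wedge H)$ is
$$\psi\bar\xi_n=\sum_{i+j=n}\bar\xi_i\otimes\bar\xi_j^{\,p^i},\qquad \psi\bar\tau_n=1\otimes\bar\tau_n+\sum_{i+j=n}\bar\tau_i\otimes\bar\xi_j^{\,p^i};\tag{1}$$
see [V1], [HKØ], [Sp, Theorem 10.26] and [GR, §2].

Give $\bar\tau_i$ ($i\ge0$) and $\bar\xi_i$ ($i\geq1$) *weight* $p^i$, and extend additively to monomials. To avoid confusion, we call the second entry of a bidegree the *twist*. The *Brown–Gitler comodule* $N(k)\subset\mathcal A$ is spanned by the monomials of weight at most $k$. The *integral Brown–Gitler comodule* $N_0(k)\subset H_{**}H\mathbb Z$ is spanned by those among them that do not involve $\bar\tau_0$.

### Previous results

In topology, these comodules are realized by finite spectra [BG, Co, GJM]. Those spectra filter the Thom spectra of the Hopkins–Mahowald theorem [M1, CDGM]. Mahowald and Kane used them to split $bo\wedge bo$ and $BP\langle1\rangle\wedge BP\langle1\rangle$ [M2, Ka]. There are $C_2$-equivariant constructions [BW, HW, LPT1].

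To my knowledge, the best motivic results are the following.

- Morris, Petersen and Tatum [MPT] split $BPGL\langle1\rangle\wedge BPGL\langle1\rangle$ into Adams covers over $\mathbb C$, $\mathbb R$ and $\mathbb F_q$, extending [LPT2]. They note that no construction of motivic Brown–Gitler spectra is known, and call this a principal obstruction to spectrum-level splittings.
- For $kq\wedge kq$ there are computations of homotopy groups over these fields [CQ, Mo], but no spectrum-level splitting.
- Cranford [Cr, Question 1.1] asks whether $H\mathbb F_2$ is a motivic Thom spectrum, and leaves the question open. He proves a $p$-complete version over $\mathbb C$ relative to $MGL$.

### New results

**Theorem A.** For every $k\ge0$ there are motivic spectra $B(k)$ and $B_0(k)$ over $S$, with maps $\iota:B(k)\to H$ and $\iota_0:B_0(k)\to H\mathbb Z$, such that:

1. The $p$-localizations of $B(k)$ and $B_0(k)$ are finite cell complexes.
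2. The maps $H\wedge\iota$ and $H\wedge\iota_0$ are the inclusions of the free summands on the monomials of weight at most $k$.

Hence $H_{**}B(k)\cong N(k)$ and $H_{**}B_0(k)\cong N_0(k)$ as $\mathcal A$-comodules over every $\mathbb Z[1/p]$-scheme.

**Theorem B.**

1. The map $\operatorname{colim}_kB(k)\to H\mathbb F_p$ is an equivalence over $S$.
2. Over $\mathbb Z[1/2]$, the spectrum $H\mathbb F_2$ is the motivic Thom spectrum of a stable spherical fibration. Its base is the classifying space of the partial monoid of configurations in $\mathbb A^1$.

No completion is needed in Theorem B. Part 2 answers Cranford's question over every field of characteristic not $2$.

**Theorem C.** Over every field of characteristic not $p$, after $p$-completion,
$$BPGL\langle1\rangle\wedge BPGL\langle1\rangle\simeq\bigvee_{k\ge0}\Sigma^{2k(p-1),\,k(p-1)}BPGL\langle1\rangle\wedge B_0(k).$$
Over every field of characteristic not $2$, after $(2,\eta)$-completion,
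$$kq\wedge kq\simeq\bigvee_{i\ge0}\Sigma^{4i,2i}\,kq\wedge B_0(2i).$$

As in [MPT], $BPGL\langle1\rangle$ means $kgl_{(2)}$ for $p=2$ and the connective Adams summand for odd $p$. By a Brown–Gitler spectrum we mean a realization as in Theorem A. We do not study the classical surjectivity property for the homology of spaces, or bases of residue characteristic $p$.

The construction is modelled on the configuration-space filtration of Mahowald's Thom spectrum, written as Segal's bar construction on a partial monoid [Se]. The main step is a sharp upper bound on the number of Tate cells (§5). Steinberger's calculation of Dyer–Lashof operations supplies the matching lower bound.

We repeatedly use the following fact, valid over $S$ and over fields of characteristic not $p$:
$$H^{a,b}=0\ \text{ unless }\ 0\le a\le b,\qquad H^{0,0}=\mathbb F_p.\tag{2}$$
For fields it follows from the norm residue theorem [V2]. For $S$ it follows by localization, since the residue map $K_b^M(\mathbb Q)\to\bigoplus_qK^M_{b-1}(\mathbb F_q)$ is onto.

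## 2. The construction

For $\lambda\in\mathbb N^r$, let $\mathrm{Conf}_\lambda\subset\mathbb A^{|\lambda|}$ be the open subscheme of tuples $(f_1,\dots,f_r)$ of monic polynomials of degrees $\lambda_i$ whose product has invertible discriminant. Equivalently, it parametrizes disjoint finite étale subschemes $Z_1,\dots,Z_r$ of $\mathbb A^1$. We write $Z=Z_1\sqcup\dots\sqcup Z_r$.

Let $Q^K_r(k)$ be the smooth scheme of tuples $(a,Z_1,\dots,Z_r,\pi,\sigma)$, where

- $a\ge0$ is an integer with $a+\deg Z\le k$;
- $\pi:\mathcal O^K\to\mathcal O_Z$ and $\sigma:\mathcal O_Z\to\mathcal O^K$ are linear maps with $\pi\sigma=1$.

We call $(\pi,\sigma)$ a *frame*, and write $\pi_i,\sigma_i$ for its components on $\mathcal O_{Z_i}$. Define self-maps of $\mathbb A^K$ by
$$\phi_i(v)=v+\sigma_i\big(\pi_i(v)^p-\pi_i(v)\big).$$
In the decomposition $\mathcal O^K=\bigoplus_j\mathcal O_{Z_j}\oplus\ker\pi$, the map $\phi_i$ raises the $i$-th component to the $p$-th power and fixes the others. It therefore preserves $\mathbb A^K-0$ and acts on $T^K=\mathbb A^K/(\mathbb A^K-0)$.

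Make $Q^K_\bullet(k)_+\wedge T^K$ into a simplicial object as follows.

- The face $d_0$ deletes $Z_1$ and adds $\deg Z_1$ to $a$.
- For $0<i<r$, the face $d_i$ replaces $Z_i,Z_{i+1}$ by their union.
- The face $d_r$ deletes $Z_r$ and applies $\phi_r$ to $T^K$.
- Degeneracies insert an empty configuration.

Deleting $Z_i$ also deletes $\pi_i$ and $\sigma_i$. The simplicial identities hold strictly, because the map $\phi$ attached to a union is the composite of the two maps $\phi$.

Extending frames by zero gives a simplicial $T$-spectrum as $K$ varies. **Define $B_0(k)$ to be its geometric realization.** Increasing $a$ by one defines $t:B_0(k-1)\to B_0(k)$, where $B_0(-1)=0$. **Define $B(k)$ by the cofibre sequence**
$$B_0(k-1)\xrightarrow{\,t\,}B_0(k)\to B(k).\tag{3}$$
Thus $B(k)$ is obtained by collapsing all components with $a>0$.

The bundle $\mathcal O_Z$ is trivial, and infinite Stiefel varieties are $\mathbb A^1$-contractible. Forgetting frames therefore identifies each simplicial level with a finite sum of spectra $\Sigma^\infty_+\mathrm{Conf}_\lambda$. In particular $B(0)=\mathbb 1$ and $B(1)=\mathbb 1/p_\epsilon$. Here $p_\epsilon=\sum_{i=0}^{p-1}\langle(-1)^i\rangle$ is the class of $w\mapsto w^p$.

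For a smooth scheme $Y$, the space $\operatorname{Map}(\Sigma^\infty_+Y,H\mathbb Z)$ is the discrete set of locally constant integer functions on $Y$. The same holds mod $p$. A map from one of our realizations to $H\mathbb Z$ or $H$ is therefore a function on the $0$-simplices on which $d_0^*$ and $d_1^*$ agree.

Since $\phi_1$ has degree $p^{\deg Z_1}$, the function $p^a$ defines $\iota_0:B_0(k)\to H\mathbb Z$. We have $\iota_0t=p\iota_0$, so (3) maps to the sequence $H\mathbb Z\xrightarrow{p}H\mathbb Z\to H$. The induced map $\iota:B(k)\to H$ is the constant function $1$. These maps are compatible with the inclusions $B(k)\to B(k+1)$.

### The Thom spectrum

Let $p=2$. Let $\Phi(k)_\bullet$ be the simplicial scheme with
$$\Phi(k)_r=\coprod_{\lambda\in\mathbb N^r,\ |\lambda|\le k}\mathrm{Conf}_\lambda,$$
whose outer faces delete a configuration and whose inner faces take unions. It maps to the bar construction of the presheaf $\mathcal F$ of groupoids of finite étale covers, under disjoint union.

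By [BH], norms make $Y\mapsto\operatorname{Aut}(\mathbb 1_Y)$ a product-preserving functor on spans of smooth schemes with finite étale forward leg. The functor corepresented by $S$ is $\mathcal F$. By Yoneda, the unit $\epsilon=-\langle-1\rangle$ gives an $E_\infty$-map
$$\mathcal F\to\operatorname{Aut}(\mathbb 1),\qquad Z\mapsto N_Z(\epsilon).$$
Delooping gives a spherical fibration $|\Phi(k)_\bullet|\to B\mathcal F\to\operatorname{Pic}(\mathrm{SH})$. Let $M(k)$ be its Thom spectrum in the sense of [BH, §16]. Explicitly,
$$M(k)=\Sigma^\infty_+|\widetilde\Phi(k)_\bullet|\wedge_{\Sigma^\infty_+\mathcal F}\mathbb 1,\tag{4}$$
where $\widetilde\Phi(k)_r=\Phi(k)_r\times\mathcal F$ and $d_r$ adds $Z_r$ to the last factor.

So $M(k)$ is the realization of a simplicial spectrum with terms $\Sigma^\infty_+\Phi(k)_r$, whose last face is multiplied by $N_{Z_r}(\epsilon)$. Since $1-\epsilon=2_\epsilon$, we have $M(1)=\mathbb 1/2_\epsilon$. The constant function $1$ again defines $\iota:M(k)\to H$.

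## 3. Admissible filtrations

Let $D_k$ be the suspension spectrum of the pointed simplicial scheme
$$[r]\longmapsto\Big(\coprod_{\lambda\in\mathbb N^r,\ |\lambda|=k}\mathrm{Conf}_\lambda\Big)_+.$$
Inner faces take unions. An outer face deletes the outer configuration if it is empty, and otherwise maps to the base point.

Consider a sequence $\mathbb 1=X(0)\to X(1)\to\cdots$ with colimit $X(\infty)$, together with a map $\iota:X(\infty)\to H$ extending the unit. Call it *admissible* if the following hold.

- **(A1)** $X(k)/X(k-1)\simeq D_k$.
- **(A2)** There are maps $\mu:X(k)\wedge X(l)\to X(k+l)$ with $\iota\mu=\iota\cdot\iota$. On $X(k)\wedge X(0)$, the map $\mu$ is an automorphism of $X(k)$ followed by the structure map.
- **(A3)** The complex realization of the sequence is a filtered $E_2$-ring, and that of $X(1)$ is the mod $p$ Moore spectrum.

**Proposition 3.1.** The sequence $B(k)$ is admissible. For $p=2$, so is $M(k)$.

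*Proof for $B$.* In $B(k)/B(k-1)$, every face that deletes a nonempty configuration maps to the base point. Forgetting frames is then a simplicial equivalence to $D_k$. This gives (A1).

For (A2), let $Q_r\subset Q^K_r(k)\times Q^K_r(l)$ be the part where both integers $a$ vanish, and write $Z,Z'$ for the two configurations. Let
$$U_r\subset Q_r\times\mathbb G_m$$
be the open locus of points $(x,s)$ for which $Z$ and $Z'+s$ are disjoint. The resultant of these two configurations is monic in $s$ up to sign. Hence $\bar U_r=U_r\cup(Q_r\times\infty)$ is open in $Q_r\times(\mathbb P^1-0)$.

The simplicial operators preserve these open sets and the coordinate $s$. Smash with $T^K\wedge T^K$, realize, and let $K$ vary. From $Q$, $U$ and $\bar U$ we obtain spectra $W=B(k)\wedge B(l)$, $\mathsf U$ and $\bar{\mathsf U}$.

There is a projection $q:\mathsf U\to W$. There is also a map $m:\mathsf U\to B(k+l)$, which forms the configurations $Z_i\sqcup(Z_i'+s)$ and the direct sum of the frames. Here we interleave coordinates to identify $\mathcal O^K\oplus\mathcal O^K$ with $\mathcal O^{2K}$. Checking on $0$-simplices gives $\iota m=(\iota\cdot\iota)q$.

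Zariski excision gives $\bar{\mathsf U}/\mathsf U\simeq W\wedge\big((\mathbb P^1-0)/\mathbb G_m\big)$. By naturality of the boundary map, the composite
$$W\wedge\mathbb G_m\simeq\Sigma^{-1}\bar{\mathsf U}/\mathsf U\longrightarrow\mathsf U\xrightarrow{(1,s)}\mathsf U\wedge\mathbb G_m\xrightarrow{q\wedge1}W\wedge\mathbb G_m$$
is an equivalence. Since $\mathbb G_m$ is invertible, $q$ has a section, natural in $l$. Let $\mu$ be this section followed by $m$. When $l=0$, the map $m$ is $q$ followed by a levelwise equivalence. This proves (A2).

For (A3), take complex points. An embedding of several discs in a disc gives a product: add the integers $a$, take the union of the embedded configurations, and take the direct sum of the frames. These products commute strictly with the simplicial operators, with permutations, and with composition of embeddings. The realization is thus a filtered algebra over the little discs operad in unitary spectra. Finally, $p_\epsilon$ realizes to $p$.

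*Proof for $M$.* In (4), the $k$-th filtration quotient of $\Sigma^\infty_+|\widetilde\Phi_\bullet|$ is the free module $D_k\wedge\Sigma^\infty_+\mathcal F$. This gives (A1).

For (A2), use the same open sets $U$ and $\bar U$, without frames. The union map lies over the addition of $B\mathcal F$, so it induces a map of Thom spectra. The argument above then applies unchanged.

Complex realization is symmetric monoidal, preserves colimits, and sends $\mathcal F$ to $\coprod_nB\Sigma_n$. By (4), it sends $M(k)$ to the Thom spectrum of
$$|\Phi(k)_\bullet(\mathbb C)|\to B\Big(\coprod_n B\Sigma_n\Big)\to BGL_1(\mathbb S).$$
The first map is a filtered $E_2$-map and the second is an $E_\infty$-map. This gives (A3). ∎

## 4. Cellularity

**Proposition 4.1.** Over $S$, the $p$-localizations of $\Sigma^\infty_+\mathrm{Conf}_\lambda$ and of $D_k$ are finite cell complexes.

*Proof.* Work $p$-locally. For a separated finite type morphism $f:Y\to S$, put $c(Y)=f_!\mathbb 1$. This sends open–closed decompositions to cofibre sequences. If $Y$ is open in $\mathbb A^n$, then $c(Y)=\Sigma^{-2n,-n}\Sigma^\infty_+Y$.

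By [EK, Theorem 2.1.1], pullback along a universal homeomorphism of $S$-schemes is an equivalence of $p$-local stable motivic categories. So $c$ is invariant under finite universal homeomorphisms.

Induct on $n=|\lambda|$. Stratify the space $\mathbb A^n$ of all tuples $(f_1,\dots,f_r)$ by the number $j$ of distinct geometric roots of $\prod f_i$. The open stratum is $\mathrm{Conf}_\lambda$.

Consider families $\kappa=(\kappa_m)$ of natural numbers, indexed by $m\in\mathbb N^r-0$, with $\sum\kappa_mm=\lambda$ and $\sum\kappa_m=j$. Each gives a finite map
$$\prod_m\mathbb A^{\kappa_m}\to\mathbb A^n,\qquad(g_m)\mapsto\Big(\prod_mg_m^{m_i}\Big)_i.$$
The preimage of the $j$-th stratum is $\mathrm{Conf}_\kappa$. The map from $\coprod_\kappa\mathrm{Conf}_\kappa$ to that stratum is finite and bijective on geometric points, so it is a universal homeomorphism.

By induction, $c$ of every stratum with $j<n$ is a finite cell complex. So is $c(\mathbb A^n)$, and therefore so is $c(\mathrm{Conf}_\lambda)$. The claim for $D_k$ follows from its finite skeletal filtration. ∎

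With (A1) and (3), this proves Theorem A(1).

## 5. The upper bound

In this section the base is $\mathbb C$. Thus $\mathbb M=\mathbb F_p[\tau]$, and we put $\bar H=H/\tau$.

**Theorem 5.1.** The dimension of $\bar H^{a,b}(D_k)$ is at most the number of monomials $\bar\tau^E\bar\xi^R$ of weight $k$ and bidegree $(a,b)$.

### Cycle complexes

We use Rost's complex [R]
$$C(Y)=\bigoplus_{x\in Y}K^M_*(\kappa(x))/p,$$
whose differential has residue components $\partial_{x,x'}$. Place $K_n^M(\kappa(x))/p$ in bidegree $(2\dim x-n,\ \dim x-n)$. We need the following standard properties.

- Open–closed decompositions give short exact sequences.
- A finite bijective map induces an isomorphism, since the characteristic is zero.
- A finite flat map has a pullback. For $y\mapsto x$, its component is restriction to $\kappa(y)$ multiplied by the length of the fibre at $y$.
- The homology of $C(\mathbb A^j)$ is $\mathbb F_p$ in bidegree $(2j,j)$, generated by the fundamental class.
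- External products $C(Y)\otimes C(Y')\to C(Y\times Y')$ are compatible with these operations. They are quasi-isomorphisms when $Y$ is an affine space.

By the norm residue theorem, the cofibre of $\tau:\mathbb F_p(b-1)\to\mathbb F_p(b)$ is $\mathcal K^M_b/p[-b]$. Its Gersten resolution is natural for étale maps. So for $Y$ smooth of dimension $k$, the complex $C(Y)$ computes $\bar H^{**}(Y)$ naturally for étale maps, with the regrading
$$(a,b)\longmapsto(2k-a,\ k-b).\tag{5}$$

**Lemma 5.2.** If $L\supset\mathbb C$ is a field, every torsion element of $K_n^M(L)$ is divisible by $p$.

*Proof.* It suffices to show that $p^r:K^M_n(L)/p\to K^M_n(L)/p^{r+1}$ is injective. After trivializing the roots of unity, the norm residue theorem identifies this map with $H^n(L,\mathbb Z/p)\to H^n(L,\mathbb Z/p^{r+1})$. The same theorem shows that $H^{n-1}(L,\mathbb Z/p^{r+1})\to H^{n-1}(L,\mathbb Z/p^r)$ is onto. Apply the long exact sequence. ∎

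### Proof of Theorem 5.1

The homology of a cosimplicial complex will mean that of its normalized total complex. Cosimplicial degree $r$ contributes $(-r,0)$ to the bidegree.

**Step 1: all polynomials.** Let $\mathrm{Div}=\coprod_j\mathbb A^j$ be the monoid of monic polynomials. Define a cosimplicial complex by $\Omega^r=C(\mathrm{Div}^r)$.

- Inner cofaces are flat pullbacks along multiplication.
- Outer cofaces are the inclusions of the components whose first, respectively last, polynomial is $1$.
- Codegeneracies restrict to the components where one polynomial is $1$.

It splits as $\bigoplus_k\Omega_k$ by total polynomial degree, which we call the weight. The normalized complex in weight $k$ has only terms with $r\le k$.

Pullback preserves fundamental classes. After taking homology at each level, the normalized complex of $\Omega_k$ therefore has one generator for each composition of $k$. For $k\ge2$ it is the augmented cochain complex of a simplex, and is acyclic. Hence
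$$H(\Omega_0)=\mathbb F_p\text{ in bidegree }(0,0),\quad H(\Omega_1)=\mathbb F_p\text{ in bidegree }(1,1),\quad H(\Omega_k)=0\ \ (k\ge2).\tag{6}$$

For a point $x=(f_1,\dots,f_r)$ of $\mathrm{Div}^r$, let $m$ run over the multiplicities of the geometric roots of each $f_i$. Put
$$e(x)=\prod m!,\qquad \ell_j(x)=\sum\lfloor m/p^j\rfloor,\qquad \nu(x)=\nu_p(e(x))=\sum_{j\ge1}\ell_j(x).$$
If $x$ specializes to $x'$, roots can only merge. So $e(x)$ divides $e(x')$, and $\ell_j(x)\le\ell_j(x')$.

Suppose $y\mapsto x$ under multiplication of two adjacent polynomials. The length of the fibre at $y$ is
$$e(x)/e(y)=\prod\binom{m+m'}{m},$$
where $m,m'$ are the multiplicities of a root in the two factors. By Kummer's theorem, this length is nonzero mod $p$ exactly when all the $\ell_j$ agree at $x$ and $y$.

**Step 2: $p$-th-power-free polynomials.** Let $P\subset\mathrm{Div}$ be the open subscheme where all multiplicities are less than $p$. By Step 1, the conditions $\ell_1\ge n$ define a filtration of $\Omega$ by cosimplicial subcomplexes. Its zeroth quotient is a cosimplicial complex $\Pi$ with $\Pi^r=C(P^r)$.

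Every monic polynomial is uniquely $gh^p$ with $g\in P$. Thus $\mathbb A^j$ is stratified by the images of finite bijections from the schemes $P_{j-pn}\times\mathbb A^n$. By induction on $j$, the external product $C(P_j)\otimes C(Y)\to C(P_j\times Y)$ is a quasi-isomorphism for every $Y$.

The same factorization identifies $\mathrm{gr}_{\ell_1}\Omega^r$ with $C(P^r\times\mathrm{Div}^r)$. Write $m=m_0+pm_1$ and $m'=m_0'+pm_1'$ with $0\le m_0,m_0'<p$. Lucas's theorem gives
$$\binom{m+m'}{m}\equiv\binom{m_0+m_0'}{m_0}\binom{m_1+m_1'}{m_1}\pmod p,$$
and both sides vanish if $m_0+m_0'\ge p$. Hence the external product $\Pi^r\otimes\Omega^r\to\mathrm{gr}_{\ell_1}\Omega^r$ is a cosimplicial map. By the Eilenberg–Zilber theorem, the $n$-th quotient of $\Omega_k$ has homology
$$H(\Pi_{k-pn})\otimes H(\Omega_n).$$

By (6), only $n=0$ and $n=1$ contribute. For $k\ge2$ the complex $\Omega_k$ is acyclic, so $H(\Pi_k)$ is $H(\Pi_{k-p})$ shifted by $(2,1)$. For $k\le1$ we have $\Pi_k=\Omega_k$. Therefore $H(\Pi)$ has a basis
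$$u^\varepsilon v^n\qquad(\varepsilon\in\{0,1\},\ n\ge0),$$
where $u$ has weight $1$ and bidegree $(1,1)$, and $v$ has weight $p$ and bidegree $(2,1)$. The monomial notation only records gradings.

**Step 3: all digits.** Filter $\Omega$ by $\nu$, and let $G$ be the associated graded. A specialization preserves $\nu$ exactly when it preserves every $\ell_j$. The unique factorization $f=\prod_{i\ge0}g_i^{p^i}$ with $g_i\in P$ therefore identifies $G^r$ with $C(P^r\times P^r\times\cdots)$. Only finitely many factors matter in each weight.

As in Step 2, Lucas's theorem and external products give $H(G)=\bigotimes_{i\ge0}H(\Pi)$, with the weights in the $i$-th factor multiplied by $p^i$. So $H(G)$ has the same graded dimension as
$$\Lambda(u_0,u_1,\dots)\otimes\mathbb F_p[v_1,v_2,\dots],\tag{7}$$
where $u_i$ and $v_i$ have weight $p^i$ and bidegrees $(1,1)$ and $(2,1)$. Under (5), these become the bidegrees of $\bar\tau_i$ and $\bar\xi_i$.

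**Step 4: moving the multiplicities.** Define a second cosimplicial complex $\Omega'$ on the same groups as $\Omega$. Its differential has components
$$\frac{e(x')}{e(x)}\,\partial_{x,x'}.$$
Its inner cofaces are the restriction maps *without* multiplicities. The other cosimplicial operators are unchanged.

We must check that this is a cosimplicial complex. All the operators are defined on integral Milnor $K$-groups. After tensoring with $\mathbb Q$, they are conjugate to the operators of $\Omega$, by multiplication by $e(x)$ on the summand at $x$. The required identities therefore hold up to torsion. By Lemma 5.2 they hold mod $p$.

In $\Omega'$, the differential preserves $\nu$ and the cofaces do not increase it. So $\Omega'$ is filtered by the conditions $\nu\le n$, and the filtration is finite in each weight. Multiplication by the prime-to-$p$ part of $e(x)$ is an isomorphism from $G$ to its associated graded. Hence (7) bounds the graded dimension of $H(\Omega')$.

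**Step 5: $\Omega'_k$ computes $\bar H^{**}(D_k)$.** Restrict to the locus where $f_1\cdots f_r$ is squarefree. There $e=1$, so we obtain a surjection of cosimplicial complexes
$$\Omega'^{\,r}_k\longrightarrow\bigoplus_{\lambda\in\mathbb N^r,\ |\lambda|=k}C(\mathrm{Conf}_\lambda).$$
The structure maps of $D_k$ are étale away from the base point. So the target computes $\bar H^{**}(D_k)$ under (5). It remains to show that the kernel is acyclic.

Filter the kernel by the dimension of points. The associated graded is a direct sum over the points $x\in\mathbb A^k$ whose polynomial $f$ is not squarefree. Fix such a point, and let $\Gamma$ be the absolute Galois group of $\kappa(x)$.

Let $\mathcal K$ be the additive contravariant functor on finite $\Gamma$-sets that sends an orbit to $K_*^M/p$ of the corresponding field. Let $\mathcal D$ be the $\Gamma$-poset of monic divisors of $f$ over the algebraic closure. Factorizations $f=f_1\cdots f_r$ correspond to chains $1=d_0\mid d_1\mid\dots\mid d_r=f$. The summand at $x$ is therefore the complex of $\mathcal K$-cochains of the nerve of $\mathcal D$, relative to the union of the nerves of $\mathcal D-\{1\}$ and $\mathcal D-\{f\}$.

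Let $\operatorname{rad}d$ be the product of the distinct linear factors of $d$. Since $f$ is not squarefree, $\operatorname{rad}f$ is neither $1$ nor $f$. The relations
$$d\ \ge\ \operatorname{rad}d\ \le\ \operatorname{rad}f$$
then give equivariant simplicial contractions of all four posets $\mathcal D$, $\mathcal D-\{1\}$, $\mathcal D-\{f\}$ and $\mathcal D-\{1,f\}$ onto the vertex $\operatorname{rad}f$. By Mayer–Vietoris, the relative cochain complex is acyclic. This proves Theorem 5.1. ∎

## 6. Proof of Theorem A

Return to the base $S$. Let $\mathcal T$ be the smallest full stable subcategory of $H$-modules containing all $\Sigma^{a,b}H$.

By (2), there are no nonzero maps from a generator to one of smaller twist. The generators of a fixed twist generate a copy of the category of finite complexes of $\mathbb F_p$-vector spaces. So every $E\in\mathcal T$ has a natural finite filtration with quotients
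$$E_{\ge b}/E_{\ge b+1}\simeq\bigoplus_aV_{a,b}(E)\otimes\Sigma^{a,b}H.$$
The finite-dimensional spaces $V_{a,b}(E)$ are additive in $E$ and unchanged by base change to $\mathbb C$. They all vanish only if $E=0$. Over $\mathbb C$, the dual of $V_{a,b}(E)$ is $[E,\Sigma^{a,b}\bar H]_H$, because $\pi_{**}\bar H=\mathbb F_p$.

**Proposition 6.1.** Let $X$ be admissible. There are elements
$$y_i=\bar\tau_i+\delta_i\in\mathcal A,\qquad \delta_i\in H^{1,1}(S)\otimes\mathbb F_p[\bar\xi_1,\bar\xi_2,\dots],$$
such that $H\wedge X(k)\to H\wedge H$ is the inclusion of the free summand on the monomials $y^E\bar\xi^R$ of weight at most $k$. If $p$ is odd, then $\delta_i=0$. For every $p$, the map $H\wedge X(\infty)\to H\wedge H$ is an equivalence.

*Proof.* By (A1) and Proposition 4.1, $H\wedge X(k)$ lies in $\mathcal T$. Theorem 5.1 gives
$$\dim V_{a,b}(H\wedge X(k))\le\#\{\text{monomials of weight}\le k\text{ and bidegree }(a,b)\}.\tag{8}$$

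*Topological classes.* By (A1) and (A3), the complex realization of $X(\infty)$ is a connective $E_2$-ring whose $\pi_0$ is a quotient of $\mathbb F_p$. The map $\iota$ shows that this quotient is $\mathbb F_p$. So $\iota$ realizes to the Postnikov truncation, which is an $E_2$-map.

The image of the homology of the Moore spectrum contains $\bar\tau_0$. By Steinberger [St, §2], the top Dyer–Lashof operation of an $E_2$-ring sends $\bar\tau_i$ to a unit multiple of $\bar\tau_{i+1}$, and $\beta\bar\tau_i=\pm\bar\xi_i$. At $p=2$, read $\bar\tau_i=\zeta_{i+1}$ and $\bar\xi_i=\zeta_i^2$. The Dyer–Lashof operation multiplies filtration by $p$. Hence $\bar\tau_i$ is in the image of the homology of the realization of $X(p^i)$.

*Motivic classes.* Put $k=p^i$ and $E=H\wedge X(k)$. Every monomial of weight at most $k$ has twist at most $k-1$. The only one with first degree $2k-1$ is $\bar\tau_i$.

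By (8), it follows that $\pi_{2k-1,k-1}E=V_{2k-1,k-1}(E)$. It also follows that this group surjects onto $\pi_{2k-1}$ of the realization of $E$. So there is a class $x_i\in H_{2k-1,k-1}X(k)$ over $S$ whose image $y_i\in\mathcal A$ realizes to $\bar\tau_i$.

Expand $y_i$ in the monomial basis. A monomial with coefficient in $H^{a,b}(S)$ must have $1+a-2b$ factors $\bar\tau_j$. By (2), this leaves two cases.

- If $(a,b)=(0,0)$, the coefficient is detected by realization. These terms sum to $\bar\tau_i$.
- If $(a,b)=(1,1)$, the monomial involves only the $\bar\xi_j$ and has twist $p^i$. Twists of monomials are divisible by $p-1$, so this forces $p=2$.

Thus $y_i$ has the stated form. The same count shows that the image of $\beta x_i$ has coefficients in $\mathbb F_p$, so that image is $\pm\bar\xi_i$.

*Conclusion.* The monomials $y^E\bar\xi^R$ form a basis of $H\wedge H$, because the change of basis is unitriangular for the filtration by the number of factors $\bar\tau_j$. By (A2), those of weight at most $k$ lift to $H_{**}X(k)$.

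The lifts define a map from the corresponding free module to $H\wedge X(k)$. It is a split monomorphism, since its composite to $H\wedge H$ is one. By (8), all the $V_{a,b}$ of its cofibre vanish. So it is an equivalence. Taking the colimit over $k$ gives the last assertion. ∎

**Lemma 6.2.** For $X=B$ and $p=2$, all the $\delta_i$ vanish.

*Proof.* Since $H^{1,1}(S)\subset H^{1,1}(\mathbb Q)$, we may work over $\mathbb Q$. We first show that
$$Sq^{2k}\iota=0\quad\text{on }B(k)\qquad(k\ge1).\tag{9}$$

Identify $\mathcal O^k$ with the polynomials of degree less than $k$. Let $Q'_r\subset Q^k_r(k)$ be the locus where $a=0$ and $\pi$ is restriction of polynomials to $Z$. It is an affine space bundle over the configuration spaces. Hence $\Sigma^{2k,k}B(k)$ is the suspension spectrum of $|Q'_{\bullet+}\wedge T^k|$.

On this locus every $\phi_j$ fixes the constant polynomial $1$. So there is a cofibre sequence of simplicial pointed spaces
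$$Q'_{\bullet+}\wedge(\mathbb A^k-0,\,1)\to Q'_{\bullet+}\wedge(\mathbb A^k,1)\to Q'_{\bullet+}\wedge T^k,$$
whose middle term is contractible. Thus $|Q'_{\bullet+}\wedge T^k|$ is a simplicial suspension, and cup squares vanish on it. On a class of bidegree $(2k,k)$, the operation $Sq^{2k}$ is the cup square [V1, §9]. This proves (9).

Now suppose $\delta_j=0$ for $j<i$, and put $k=2^i$. The image of $H_{**}B(k)$ is a subcomodule. It has a basis consisting of $y_i$ and the monomials of weight at most $k$ other than $\bar\tau_i$. By (1), no $\bar\tau_j$ occurs in the right tensor factors of $\psi(y_i)-1\otimes y_i$. It follows that
$$\psi(\delta_i)-1\otimes\delta_i\in\mathcal A\otimes N(k).$$

Let $\mathcal P=\mathbb F_2[\bar\xi_1,\bar\xi_2,\dots]$, and let $\mathcal P_{\le k}$ be its part of weight at most $k$. Write $\delta_i=\sum c\,m_c$, where $c$ runs over a basis of $H^{1,1}$ and $m_c\in\mathcal P$ has twist $k$. The classes $c$ are invariant, so each $m=m_c$ satisfies
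$$\psi(m)-1\otimes m\in\mathcal P\otimes\mathcal P_{\le k}.\tag{10}$$

Graded by twist, $\mathcal P$ is the classical dual Steenrod algebra. The classical description of Brown–Gitler modules [BG, M1] says that $\mathcal P_{\le k}$ is the annihilator of the left ideal generated by the $\chi Sq^j$ with $2j>k$.

A solution of (10) is annihilated by $\theta\cdot\chi Sq^j$ whenever $2j>k$ and $\deg\theta>0$. Moreover, $\mathcal P_{\le k}$ is zero in twist $k$. So a solution of twist $k$ is determined by its pairing with $\chi Sq^k$. The primitive element $\xi_1^k$ is a nonzero solution, and therefore $\delta_i=c\,\xi_1^k$ for some $c\in H^{1,1}$.

Finally, $Sq^{2k}$ is dual to $\xi_1^k$ in the unconjugated Milnor basis [V1, §13]. It pairs to zero with $\bar\tau_i=\sum_j\bar\xi_{i-j}^{\,2^j}\tau_j$. By (9),
$$c=\langle Sq^{2k},y_i\rangle=\langle Sq^{2k}\iota,x_i\rangle=0.\qquad∎$$

This proves Theorem A for $B(k)$.

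For $B_0(k)$, recall that $H\wedge H\mathbb Z$ is the summand of $H\wedge H$ on the monomials $m$ without $\bar\tau_0$. The boundary $\partial:\mathcal A\to\Sigma^{1,0}H_{**}H\mathbb Z$ sends $m$ to $0$ and $\bar\tau_0m$ to $\pm m$.

Suppose inductively that $\iota_0$ identifies $H_{**}B_0(k-1)$ with $N_0(k-1)$. Then the boundary map of (3) is the restriction
$$\partial:N(k)\to\Sigma^{1,0}N_0(k-1).$$
It is onto, with kernel $N_0(k)$. So $\iota_0$ identifies $H_{**}B_0(k)$ with $N_0(k)$. All the modules involved are cellular, so the statement about $H$-modules follows. That statement is stable under base change, and Theorem A is proved. ∎

## 7. Proof of Theorem B

**Lemma 7.1.** Work over a perfect field of characteristic not $p$. If $C$ is bounded below in the homotopy $t$-structure and $H\wedge C=0$, then $C/(p,\eta)=0$.

*Proof.* Otherwise, let $\mathcal G$ be the lowest nonzero homotopy module of $C/(p,\eta)$. Since $\underline\pi_0H=\underline K^{MW}_*/(p,\eta)$, the corresponding homotopy module of $H\wedge C/(p,\eta)$ is $\mathcal G/(p,\eta)$. This quotient therefore vanishes. But $p$ and $\eta$ act nilpotently on $\mathcal G$, so $\mathcal G=0$. ∎

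Let $X$ be $B$ or $M$. We show that $\iota:X(\infty)\to H$ is an equivalence. Equivalences over $S$ can be checked on residue fields [BH, Proposition B.3], so we work over a prime field $F$.

**Claim.** The unit $\mathbb 1\to X(2)$ is annihilated by $\eta$ and by $p$.

It is annihilated by $p_\epsilon$, and $p_\epsilon\equiv p\pmod\eta$. So it suffices to treat $\eta$. For odd $p$ we have $\eta p_\epsilon=\eta$, which proves the claim.

Let $p=2$. The unit annihilates $d_0-d_1$ on the $1$-simplices. Restrict to the configurations $z^2=d$, with $d\in\mathbb G_m$. We obtain a map $\Sigma^\infty_+\mathbb G_m\to\mathbb 1$. By Morel's computation of the zeroth stem [Mor], such maps form the group $GW(F)\oplus K^{MW}_{-1}(F)$. This group embeds in $GW(F(d))$ by $(\alpha,\gamma)\mapsto\alpha+\gamma[d]$.

For $X=B$, the face $d_0$ is zero. The face $d_1$ is the degree of
$$(x,y)\mapsto(x^2+dy^2,\ 2xy).$$
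We compute it by summing local degrees over the fibre of $(1,0)$ [KW]. The two points $(\pm1,0)$ have Jacobian $4$. The quadratic point $x=0$, $dy^2=1$ has Jacobian $-4$. So the degree is
$$2+\langle-2\rangle+\langle-2d\rangle.$$

For $X=M$, the face $d_0$ is $1$ and the face $d_1$ is $N(\epsilon)$. Here $N$ is the Rost norm for $F(\sqrt d)/F(d)$ [BH, §10]. We have $N\langle-1\rangle=1$ and $N(x+y)=N(x)+N(y)+\operatorname{tr}(x\bar y)$. Applying the latter to $1+(-1)$ gives
$$N(\epsilon)=N(-1)=\langle2\rangle+\langle2d\rangle-1.$$

Since $\langle d\rangle=1+\eta[d]$, in both cases the component $\gamma$ is a unit multiple of $\eta$. This proves the claim.

By (A2), both $p$ and $\eta$ now annihilate every structure map $X(k)\to X(k+2)$. So $X(\infty)$ vanishes after inverting $p$, and also after inverting $\eta$. The same holds for $H$, and hence for the cofibre $C$ of $\iota$.

Proposition 6.1 and Lemma 7.1 give $C/(p,\eta)=0$. Therefore $C/p=(C/p)[\eta^{-1}]=0$, and then $C=C[p^{-1}]=0$. This proves both parts of Theorem B. ∎

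## 8. Proof of Theorem C

Base change from the prime field preserves the spectra involved and preserves equivalences mod $(p,\eta)$. So we may assume that the field is perfect.

Define the quotient Hopf algebroids
$$\mathcal E(1)=\mathcal A/(\bar\xi_1,\bar\xi_2,\dots,\bar\tau_2,\bar\tau_3,\dots),\qquad \mathcal A(1)=\mathcal A/(\bar\xi_1^2,\bar\xi_2,\dots,\bar\tau_2,\bar\tau_3,\dots)\quad(p=2).$$
Let $(R,\mathcal E)$ be either $(BPGL\langle1\rangle,\mathcal E(1))$ or $(kq_{(2)},\mathcal A(1))$. Then $R$ is a connective ring spectrum, $H\wedge R$ is a free $H$-module, and $H_{**}R$ is the subalgebra $\mathcal A\,\square_{\mathcal E}\,\mathbb M$ of $\mathcal A$. See [Ho, Theorem 6.19], [NSØ] and [ARØ].

Let $L_k$ be the span of the monomials of weight exactly $pk$ that involve neither $\bar\tau_0$ nor $\bar\tau_1$. By (1), there are decompositions of $\mathcal E$-comodules
$$H_{**}BPGL\langle1\rangle=\bigoplus_kL_k,\qquad H_{**}kq=\bigoplus_iL_{2i}.$$

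For a monomial $m$, let $m^+$ be obtained by raising every index by one. By (1) again, the rule $m\mapsto\bar\xi_1^{\,k-\operatorname{wt}m}\,m^+$ gives the familiar isomorphism
$$\Sigma^{2k(p-1),\,k(p-1)}N_0(k)\cong L_k\tag{11}$$
of $\mathcal E(1)$-comodules. For $p=2$ and $k$ even, it is an isomorphism of $\mathcal A(1)$-comodules.

Write $\operatorname{Ext}^{s,(a,b)}$ for filtration $s$, stem $a$ and twist $b$.

**Lemma 8.1.** If $s\ge1$, $b\ge0$ and $a<2b$, then $\operatorname{Ext}^{s,(a,b)}_{\mathcal E(1)}(L_k,L_l)=0$.

*Proof.* Filter the cobar complex by giving a coefficient in $H^{a',b'}$ filtration $a'+b'$. The filtration is finite in each degree. The associated graded is $\mathbb M$ tensored with the cobar complex over $\Lambda=\Lambda_{\mathbb F_p}(\bar\tau_0,\bar\tau_1)$ for the reductions $\bar L_k$ and $\bar L_l$.

By (2), replacing $(a,b)$ by $(a+a',b+b')$ preserves the hypotheses. So it suffices to prove the vanishing over $\Lambda$.

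The operators dual to $\bar\tau_0$ and $\bar\tau_1$ are the derivations $\bar\tau_j\mapsto\bar\xi_j$ and $\bar\tau_j\mapsto\bar\xi_{j-1}^{\,p}$. Their homologies on $\bigoplus_k\bar L_k$ are $\mathbb F_p[\bar\xi_1]$ and $\mathbb F_p[\bar\xi_1,\bar\xi_2,\dots]/(\bar\xi_j^{\,p})$. On $\bar L_k$ each is one-dimensional. Their bidegrees are
$$k(p-1)\cdot(2,1)\qquad\text{and}\qquad(k+\nu_p(k!))(p-1)\cdot(2,1).$$

Up to free summands, a finite bigraded $\Lambda$-comodule is a sum of zigzags. If both Margolis homologies are one-dimensional, there is exactly one zigzag. It is stably a shift of a tensor power of the invertible comodule $J=\Sigma^{-1,0}(\Lambda/\mathbb F_p)$; see [AP, §3]. Thus, stably,
$$\operatorname{Hom}(\bar L_k,\bar L_l)\simeq\Sigma^{(l-k)(p-1)(2,1)}J^{\otimes d},\qquad d=\nu_p(l!)-\nu_p(k!).$$

For $s\ge1$, our group is therefore the Tate cohomology of $\Lambda$ in filtration $s+d$, shifted by $(l-k)(p-1)(2,1)$. There are two cases.

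- If $s+d\ge0$, it lies in a shift of $\mathbb F_p[v_0,v_1]$, and all its classes have $a=2b$.
- If $s+d<0$, then $l<k$. Negative Tate cohomology lies in negative twists, so all its classes have $b<0$.

Neither case contributes in the stated range. ∎

**Lemma 8.2.** For $p=2$ and $s\ge1$, we have $\operatorname{Ext}^{s,(-1,0)}_{\mathcal A(1)}(L_{2i},L_{2j})=0$.

*Proof.* Use coefficients $W=\operatorname{Hom}(L_{2i},L_{2j})$ throughout. Since $\mathcal A(1)\,\square_{\mathcal E(1)}\mathbb M=\mathbb M\{1,\bar\xi_1\}$, there is an exact sequence
$$\operatorname{Ext}_{\mathcal E(1)}^{s,(b+1,b+1)}\longrightarrow\operatorname{Ext}_{\mathcal A(1)}^{s,(b-1,b)}\xrightarrow{\ h_1\ }\operatorname{Ext}_{\mathcal A(1)}^{s+1,(b,b+1)}.$$
For $s\ge1$ and $b\ge0$, the first group vanishes by Lemma 8.1. So our group injects into $h_1^{-1}\operatorname{Ext}_{\mathcal A(1)}$. It suffices to show that this localization is concentrated in degrees with $a-b\equiv0\pmod4$.

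We have $\mathbb M=(K^M_*/2)[\tau]$. Filter the cobar complex by the Milnor $K$-degree $n$ of the coefficient. The associated graded is $K_*^M/2$ tensored with the $\mathbb C$-motivic cobar complex, and $K_*^M/2$ contributes zero to $a-b$.

The degree $n$ is at most $a+s-2b$ plus a constant depending on $W$. Multiplication by $h_1$ preserves $a+s-2b$. So the filtration remains finite in each degree after inverting $h_1$, and we are reduced to the $\mathbb C$-motivic case.

In that case, by [IS],
$$h_1^{-1}\operatorname{Ext}_{\mathcal A(1)}(\mathbb M,\mathbb M)=\mathbb F_2[h_1^{\pm1},w],\qquad w\in\operatorname{Ext}^{4,(8,4)}.$$
Filter $W$ by the first degree of its basis elements. This gives a finite spectral sequence starting from $(W/\tau)\otimes\mathbb F_2[h_1^{\pm1},w]$. Both $h_0$ and $\tau$ vanish in the localized ring. So the first differential is $h_1$ times the operator dual to $\bar\xi_1$ on $W/\tau$.

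On $H_{**}kq/\tau$, this operator is the derivation with $\bar\xi_n\mapsto\bar\xi_{n-1}^2$ for $n\ge2$ that kills $\bar\xi_1^2$ and the $\bar\tau_n$. Its homology is $\Lambda(\bar\tau_2,\bar\tau_3,\dots)$. Each $\bar\tau_n$ here has $a-b=2^n\equiv0\pmod4$. By the Künneth formula, the homology of $W/\tau$ satisfies the same congruence. So do $h_1$ and $w$. ∎

*Proof of Theorem C.* Put $Y_k=\Sigma^{2k(p-1),k(p-1)}B_0(k)_{(p)}$, allowing only even $k$ in the $kq$ case. By Theorem A and (11), $Y_k$ is a finite $p$-local complex with $H_{**}Y_k\cong L_k$ as an $\mathcal E$-comodule.

The $H$-nilpotent completion of a connective spectrum is its $(p,\eta)$-completion [Man]. Denote this completion by $(-)^\wedge$. By change of rings, the Adams spectral sequence for maps $Y_k\to(R\wedge R)^\wedge$ has
$$E_2=\operatorname{Ext}_{\mathcal E}(L_k,H_{**}R).$$

The inclusion $\theta_k:L_k\to H_{**}R$ lies in $E_2^{0,(0,0)}$. The obstructions to lifting it compatibly through the Adams tower lie in the groups $E_2^{s,(-1,0)}$ with $s\ge2$. These vanish by Lemmas 8.1 and 8.2. So $\theta_k$ is realized by a map $Y_k\to(R\wedge R)^\wedge$.

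Extend these maps $R$-linearly and add them:
$$\Theta:\bigvee_kR\wedge Y_k\longrightarrow(R\wedge R)^\wedge.$$
Completion does not change $H$-homology. Under the identification $H_{**}(R\wedge Y)\cong\mathcal A\,\square_{\mathcal E}H_{**}Y$, the map $\Theta$ induces $\mathcal A\,\square_{\mathcal E}\big(\bigoplus_k\theta_k\big)$, which is an isomorphism.

Both sides become free modules after smashing with $H$, so $H\wedge\Theta$ is an equivalence. Hence $\Theta$ is an equivalence on $H$-nilpotent completions, which are the $(p,\eta)$-completions.

Finally, $\eta$ acts as zero on $MGL$-modules. So for $BPGL\langle1\rangle$, the $p$-completion suffices. ∎
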